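# Knotted Lagrangian planes, spheres and real projective spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every sufficiently large odd dimension $n$ we construct a Lagrangian $\mathbb R^n\subset\mathbb C^n$ that is standard at infinity and is not Lagrangian isotopic, with compact support, to the standard one. Implanting these knots gives Lagrangian copies of $\mathbb RP^n$ in $\mathbb CP^n$ that no symplectomorphism carries to the standard one. This disproves the isotopy form of a conjecture of Biran and Cornea. The same knots disprove the nearby Lagrangian conjecture for spheres, for tori, and for every closed spin$^c$ manifold of large odd dimension.

## 1. Introduction

### Known results

**Lagrangians in $\mathbb CP^n$.** Oganesyan [Og] constructs many monotone Lagrangians in $\mathbb CP^n$ and recalls the basic rigidity problem of the subject: how close to $\mathbb RP^n$ is a Lagrangian $L$ with $2H_1(L;\mathbb Z)=0$?

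- Such an $L$ has the mod 2 cohomology ring of $\mathbb RP^n$, by work of Seidel, Biran and Biran–Cornea (see [BC]).
- It is homotopy equivalent to $\mathbb RP^n$, by Konstantinov–Smith [KoS].
- Biran and Cornea [BC, Introduction] suggested the conjecture that $L$ is homeomorphic or diffeomorphic to $\mathbb RP^n$, "or more daringly symplectically isotopic to the standard embedding".

**Nearby Lagrangians.** Arnold's nearby Lagrangian conjecture says that a closed exact Lagrangian in $T^*Q$ is Hamiltonian isotopic to the zero section. It holds for $S^2$ [Hi] and $T^2$ [DGI]. In general the projection to $Q$ is a simple homotopy equivalence [AK]. Álvarez-Gavela, Igusa and Sullivan [AIS] used Waldhausen's tubes to produce exotic Legendrians in $J^1Q$. A recent OpenAI preprint [OA] gives an embedded counterexample for $Q=S^9\times S^{N-1}$, with $N$ large and even. That construction uses the product structure of $Q$, and its obstruction lives on the factor $S^9$. It does not cover spheres, tori or projective spaces.

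**Local knots.** Call an exact embedded Lagrangian $K\subset T^*\mathbb R^n$ a *Lagrangian knot* if it equals the zero section outside a compact set. The question whether nontrivial ones exist goes back to Arnold [Ar]. There are none for $n=2$, by Eliashberg–Polterovich [EP]. Kragh [Kr, Remark 1.2] described a possible obstruction in higher dimensions. To my knowledge no nontrivial example was known.

### The theorem

For a connected oriented $n$-manifold $Q$, let $Q\#K\subset T^*Q$ be the result of implanting $K$ in an oriented chart. Rescaling the fibres moves it into any neighbourhood of the zero section. For odd $n$, a Weinstein neighbourhood therefore gives a Lagrangian $\mathbb RP^n\#K\subset\mathbb CP^n$.

**Theorem.** *For every $k\ge2$ there is $n_0$ such that the following holds for every odd $n\ge n_0$. There are Lagrangian knots $K_0=\mathbb R^n,K_1,\dots,K_{k-1}$ in $T^*\mathbb R^n$, each diffeomorphic to $\mathbb R^n$ by a map that is the identity outside a compact set, such that for $i\ne j$:*

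**(a)** *No symplectomorphism of $\mathbb CP^n$ carries $\mathbb RP^n\#K_i$ to $\mathbb RP^n\#K_j$.*

**(b)** *Let $Q$ be any closed connected spin$^c$ $n$-manifold, and $Y$ any closed connected manifold, possibly a point. Then $(Q\#K_i)\times Y$ and $(Q\#K_j)\times Y$ are not Hamiltonian isotopic in $T^*(Q\times Y)$. Their Legendrian lifts are not Legendrian isotopic.*

**(c)** *No compactly supported Lagrangian isotopy carries $K_i$ to $K_j$.*

The Lagrangians in (a) are diffeomorphic to $\mathbb RP^n$, so they are monotone with minimal Maslov number $n+1$. By (b), the nearby Lagrangian conjecture fails for $S^n$ for all large odd $n$, and for $T^n$ for all large $n$. All the examples are smoothly isotopic to the standard ones, since long knots $\mathbb R^n\subset\mathbb R^{2n}$ are smoothly trivial for $n\geq4$.

The proof gives no explicit $n_0$, and it does not treat even-dimensional spheres or projective spaces. It leaves open whether $2H_1(L)=0$ forces $L$ to be homeomorphic to $\mathbb RP^n$.

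### Idea of the proof

Let $\mathcal M$ be the stable space of functions that are quadratic at infinity and have one nondegenerate critical point. A family $f_z$ in $\mathcal M$, parametrized by $z\in Z$, gives the generating function $f_z(w)-\langle v,w\rangle$. Its Lagrangian is embedded, and we restrict it to an annulus of vectors $v$. The linear coupling is also used in [OA], and the link between Lagrangians and pseudoisotopy theory goes back to [EG].

We want to place this block inside $\mathbb R^n$. The resulting obstruction in $\pi_{n-1}\mathcal M$ is $f$ evaluated on the framed fundamental class of $Z\times S^{N-1}$. For the product framing this vanishes, because the sphere bounds.

The new step is to pull the block back first to an *exotic sphere bundle* over $Z\times S^{N-1}$. This preserves embeddedness and changes the fundamental class. At the prime 2, $v_1$-periodicity supplies both the bundle and the family $f$, and complex K-theory shows that they pair nontrivially.

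## 2. Preliminaries

### Functions with one critical point

For a finite-dimensional inner product space $E$, put $q(x,y)=\frac12(|x|^2-|y|^2)$ on $E\oplus E$. Let $\mathcal M(E)$ be the space of smooth functions $f$ on $E\oplus E$ such that

- $\nabla(f-q)$ is bounded;
- the origin is the only critical point, and it is nondegenerate with value $0$.

We topologize it as the colimit, over the bound on $\nabla(f-q)$, of the $C^\infty_{\rm loc}$ topologies. The base point is $q$. Put $\mathcal M=\operatorname{colim}_\nu\mathcal M(\mathbb R^\nu)$, stabilizing by $f\mapsto f\oplus q$. Compact families can be made smooth by partitions of unity in the parameter.

**Cutting off.** Suppose a compact family of functions $f$ has $\nabla(f-q)$ uniformly bounded. Let $\chi$ be a bump function equal to 1 on the unit ball. The gradient of $\chi(w/R)(f-q)$ is bounded independently of $R\geq1$. So for large $R$, the linear homotopy from $f$ to $q+\chi(w/R)(f-q)$ changes nothing near the critical points and creates no new ones. We may therefore assume that $f-q$ has compact support. In particular $\mathcal M$ is weakly equivalent to the space $\mathcal M_\infty$ of [EG, Kr].

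Define $\mathcal D(E)$ similarly. It consists of the smooth maps $u:E\oplus E\to E\oplus E$ with $u-\nabla q$ bounded, $u^{-1}(0)=\{0\}$ and $du(0)$ invertible. Taking gradients gives a map
$$\nabla:\mathcal M\to\mathcal D=\operatorname{colim}_\nu\mathcal D(\mathbb R^\nu).$$
Put $N=2\nu$. Associate to $u$ its derivative at $0$ and the path of self-maps $u(\rho\,\cdot)/|u(\rho\,\cdot)|$ of $S^{N-1}$, for $0\le\rho\le\infty$. This identifies $\mathcal D(\mathbb R^\nu)$, up to weak equivalence, with the homotopy fibre of $GL_N(\mathbb R)\to\operatorname{Map}(S^{N-1},S^{N-1})$. Hence
$$\mathcal D\simeq\operatorname{hofib}(O\to G),\tag{1}$$
where $G$ is the stable monoid of self-equivalences of spheres.

### Moore spaces

Fix $r\ge2$. Let $V=S^0\cup_{2^r}e^1$ be the Moore spectrum and $P^b=S^{b-1}\cup_{2^r}e^b$ the Moore space. Then $\Sigma^\infty P^b=\Sigma^{b-1}V$, and its Spanier–Whitehead dual is $\Sigma^{-b}V$. Also $KU_0(V)=\mathbb Z/2^r$ and $KU_1(V)=0$.

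By Adams [Ad], there are an even $\ell>0$ and a K-theory equivalence $A:\Sigma^\ell V\to V$. For large $b$ it is represented by maps $A:P^{b+\ell}\to P^b$ that are suspensions of one another.

### Quoted results

Write $\widehat T$ for the $K(1)$-localization of a spectrum $T$ at the prime 2. Write $\mathrm{Wh}$ for the smooth Whitehead spectrum of a point.

**(Q1)** ([Kr, Theorem 1.4 and the discussion after it], with [WJR].) There is a fibration sequence
$$\mathcal M\to G/O\to\Omega^{\infty+1}\mathrm{Wh}.$$
The space $\mathcal M$ is connected and has finite homotopy groups. The finiteness uses a theorem of Bökstedt.

**(Q2)** ([BHM], [Ro, §3].) After 2-completion, $K(\mathbb S)\simeq\mathbb S\vee\mathrm{Wh}$ and $TC(\mathbb S)\simeq\mathbb S\vee\Sigma\mathbb CP^\infty_{-1}$. The fibre of the cyclotomic trace $K(\mathbb S)\to TC(\mathbb S)$ is built by finitely many cofibre sequences from suspensions of $ko$ and $ku$.

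**(Q3)** (Bousfield–Kuhn; see [Ku, Theorem 1.1 and §§3–4]. At height one, $T(1)$- and $K(1)$-localization agree.) There is a functor $\Phi$ from pointed spaces to $K(1)$-local spectra that preserves fibre sequences and satisfies $\Phi\Omega^\infty T\simeq\widehat T$. There are natural isomorphisms
$$[\Sigma^\infty P^a,\Phi Z]\cong\operatorname{colim}_i[P^{a+i\ell},Z].$$
For $Z=\Omega^\infty T$ they are induced by $T\to\widehat T$.

**(Q4)** (Sullivan, Kirby–Siebenmann; see [MM].) Localized at 2, $G/\mathrm{Top}$ is a product of Eilenberg–MacLane spaces.

**(Q5)** (Fibrewise smoothing theory, [KiS, Essay V].) Let $B$ be a compact smooth manifold and $d\ge5$. Every vector bundle structure on the vertical tangent microbundle of $B\times S^d\to B$ is realized, up to homotopy, by a smooth bundle $X\to B$ with a fibre-preserving homeomorphism $X\to B\times S^d$.

Direct sum $\mathcal M(E)\times\mathcal M(E')\to\mathcal M(E\oplus E')$ is associative, commutative and natural for isometries. So the linear isometries operad acts on $\mathcal M$ (Boardman–Vogt; see [Ma, Chapter I]). Since $\mathcal M$ is connected,
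$$\mathcal M\simeq\Omega^\infty\mathfrak m$$
for a connective spectrum $\mathfrak m$, which is rationally trivial by (Q1). Thus $[W,\mathcal M]=\mathfrak m^0(W)$, and addition in this group is direct sum. We write
$$\kappa:\pi_{n-1}\mathcal M=\pi_{n-1}\mathfrak m\to KU_{n-1}(\mathfrak m)$$
for the Hurewicz map.

## 3. A periodic family of functions

**Proposition 1.** *Every odd residue class mod $\ell$ contains arbitrarily large integers $a$ for which there is a based map $\varphi:P^a\to\mathcal M$ such that*

1. *the adjoint $\Sigma^\infty P^a\to\mathfrak m$ is injective on $KU_0(\Sigma^\infty P^a)=\mathbb Z/2^r$;*
2. *$\nabla\circ\varphi:P^a\to\mathcal D$ is null-homotopic.*

The reason is that $\mathbb CP^\infty$ contributes infinitely many copies of $KU$ to $\widehat{\mathfrak m}$, while all other contributions are of finite size.

Call a $K(1)$-local spectrum *small* if it lies in the thick subcategory generated by $\widehat{KO}$. Both $\widehat{KU}$ and $\widehat{\mathbb S}=\operatorname{fib}(\psi^3-1:\widehat{KO}\to\widehat{KO})$ are small. Hence $\Phi O$, $\Phi G$ and $\Phi(G/O)$ are small. By (1), so is $\Phi\mathcal D$.

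Put $\mathcal K_a(T)=KU_a(T;\mathbb Z/2^\infty)$. This group depends only on $\widehat T$, and it carries the Adams operation $\psi^3$. Define a natural homomorphism
$$h:\pi_aT\to\mathcal K_a(T),\qquad h(x)=x_*(\tfrac12),$$
where $\frac12\in\mathcal K_a(\Sigma^a\mathbb S)=\mathbb Z/2^\infty$. The image of $h$ is killed by $2$ and by $\psi^3-1$.

**Lemma 2.** *If $T$ is small, then each $\pi_aT$ is a finitely generated $\mathbb Z_2$-module, and each $\mathcal K_a(T)$ is an Artinian $\mathbb Z[\psi^3]$-module.*

Here $\mathbb Z_2$ denotes the 2-adic integers.

*Proof.* Both properties pass to suspensions, cofibres and retracts, so it suffices to treat $\widehat{KO}$. The first is clear.

The group $\mathcal K_a(KO)$ vanishes for odd $a$. For even $a$ it consists of the locally constant functions $\mathbb Z_2^\times/\{\pm1\}\to\mathbb Z/2^\infty$. The operation $\psi^3$ acts as a unit multiple of translation by a topological generator. So the $\psi^3$-invariant subgroups correspond, by Pontryagin duality, to ideals in the Noetherian ring $\mathbb Z_2[[t]]$. ∎

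Let $\mathbf E$ be the 2-completion of $\bigvee_{j\ge0}KU$. The next fact is known (compare [Ra]), and we include a proof.

**Lemma 3.** *There is a $K(1)$-equivalence $\Sigma^\infty\mathbb CP^\infty\to\mathbf E$.*

*Proof.* Let $H$ be the tautological line bundle, let $t=H-1$, and let $e_j\in\pi_0\mathbf E$ be the unit of the $j$th summand. For fixed $i\ge1$, the numbers $\binom{2^j}{i}$ tend to $0$ 2-adically. So
$$\sum_j e_j(H^{2^j}-1)$$
is an element of $t\,\pi_0(\mathbf E)[[t]]=\widetilde{\mathbf E}^0(\mathbb CP^\infty)$. This defines the map.

Recall that $KU_0(\mathbb CP^\infty;\mathbb F_2)$ and $KU_0(KU;\mathbb F_2)$ are the spaces of locally constant $\mathbb F_2$-valued functions on $\mathbb Z_2$ and on $\mathbb Z_2^\times$, respectively. The odd groups vanish. Reduced classes on $\mathbb CP^\infty$ are the functions vanishing at $0$. The class $H^m$ induces $f\mapsto f(m\,\cdot)|_{\mathbb Z_2^\times}$.

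Our map therefore induces $f\mapsto(f(2^j\,\cdot)|_{\mathbb Z_2^\times})_j$. This is an isomorphism onto the direct sum, because $\mathbb Z_2\setminus0=\bigsqcup_j2^j\mathbb Z_2^\times$. ∎

*Proof of Proposition 1.* Consider the 2-complete maps
$$\mathrm{Wh}\to K(\mathbb S)\to TC(\mathbb S)\to\Sigma\mathbb CP^\infty_{-1}\to\Sigma\Sigma^\infty\mathbb CP^\infty.$$
The last one collapses two cells. By (Q2), each has small fibre after localization. Put $\mathbf W=\Sigma^{-2}\widehat{\mathrm{Wh}}$. By Lemma 3, (Q1) and (Q3), there are maps
$$\Sigma^{-1}\mathbf E\longleftarrow\mathbf W\longrightarrow\Phi\mathcal M\simeq\widehat{\mathfrak m},$$
both with small fibre. We use only the fibration of spaces in (Q1), so no compatibility of infinite loop structures is needed.

Let $a$ be odd and large. Let $\Gamma$ be the kernel of $\pi_a\mathbf W\to\pi_a\Phi\mathcal M\to\pi_a\Phi\mathcal D$. By Lemma 2, the map $\Gamma\to\pi_{a+1}\mathbf E$ has finitely generated cokernel. So $\Gamma$ has infinite image in $\pi_{a+1}\mathbf E/2=\bigoplus_j\mathbb F_2$.

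The map $h$ is injective on $\pi_{a+1}\mathbf E/2$. Indeed, the $KU$-module structure of $\mathbf E$ carries $h(x)$ to $x\otimes\frac12\in\pi_{a+1}\mathbf E\otimes\mathbb Z/2^\infty$, and $\pi_{a+1}\mathbf E$ is torsion-free. Hence $h(\Gamma)\subset\mathcal K_a(\mathbf W)$ is infinite.

The kernel of $\mathcal K_a(\mathbf W)\to\mathcal K_a(\mathfrak m)$ is Artinian by Lemma 2. Its intersection with $h(\Gamma)$ is killed by $2$ and $\psi^3-1$, so this intersection is finite. We obtain $x\in\pi_a\widehat{\mathfrak m}$ with $h(x)\ne0$ and with zero image in $\pi_a\Phi\mathcal D$.

Since $h(x)\neq0$, the map $x_*:\mathbb Z/2^\infty\to\mathcal K_a(\mathfrak m)$ is injective. The pinch map $P^a\to S^a$ induces the inclusion $\mathbb Z/2^r\subset\mathbb Z/2^\infty$ on reduced $\mathcal K_a$. So $x\circ\mathrm{pinch}$ is injective on $\mathcal K_a$.

By (Q3), $x\circ\mathrm{pinch}$ is represented by a map $\varphi:P^{a+i\ell}\to\mathcal M$, and $\nabla\circ\varphi$ is null when $i$ is large. Since $A$ is a K-theory equivalence, the adjoint of $\varphi$ is injective on $\mathcal K_1$. Finally, for rationally trivial spectra the Bockstein $\mathcal K_1(T)\to KU_0(T)_{(2)}$ is an isomorphism. Applied to $V$ and $\mathfrak m$, this gives property 1. ∎

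## 4. An exotic sphere bundle

A compact stably framed manifold $X$ has a fundamental class $[X]\in\pi^s_{\dim X}(X/\partial X)$. The next proof iterates a periodicity operator inside a fixed $\mathrm{Top}(d)$. This follows an idea used for the Gromoll filtration by Crowley–Schick [CS].

**Proposition 4.** *For every $N\ge3$ there are*

- *a compact codimension-zero submanifold $Z\subset\mathbb R^e$,*
- *a smooth bundle $X\to Z\times S^{N-1}$ with closed fibres,*
- *a stable framing of $X$, and*
- *a stable map $\rho:Z/\partial Z\to\Sigma^tV$, with $\dim X\equiv t\pmod\ell$,*

*such that the stable composite*
$$S^{\dim X}\xrightarrow{[X]}X/\partial X\longrightarrow Z/\partial Z\xrightarrow{\rho}\Sigma^tV\tag{2}$$
*is surjective on $KU_*$.*

*Proof.* Consider the stable maps
$$\alpha_j:\Sigma^\infty P^{j\ell}=\Sigma^{j\ell-1}V\xrightarrow{A^j}\Sigma^{-1}V\xrightarrow{\rm pinch}\mathbb S.$$
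The dual $D\alpha_j:\mathbb S\to\Sigma^{-j\ell}V$ is the inclusion of the bottom cell of $V$, followed by a K-theory equivalence. So it is surjective on $KU_*$.

Regard $1+\alpha_j$ as a map $P^{j\ell}\to G$. For large $j$ it factors through the unstable map $A:P^{j\ell}\to P^{(j-1)\ell}$. For dimension reasons, $A$ is zero on reduced cohomology with any coefficients. By (Q4), the composite $P^{j\ell}\to G\to G/\mathrm{Top}$ is null.

So for some $j_1$, the map $1+\alpha_{j_1}$ lifts to $\mathrm{Top}$. By compactness it lifts to $\mathrm{Top}(d)=\mathrm{Homeo}(\mathbb R^d,0)$ for some $d\ge5$. Composing with iterates of $A$ gives lifts
$$\theta_j:P^{j\ell}\to\mathrm{Top}(d)$$
of $1+\alpha_j$ for all $j\ge j_1$, *with the same $d$*.

Choose $j\geq j_1$ with $c=j\ell-(N-1)-d\ge3$. Let $Z$ be a smooth regular neighbourhood of $P^c$ in some $\mathbb R^e$. Put $X_0=Z\times S^{N-1}\times S^d$, and give it the product of the standard stable framings. Define
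$$\Theta:X_0\to P^c\wedge S^{N-1}\wedge S^d=P^{j\ell}\xrightarrow{\theta_j}\mathrm{Top}(d).$$
We may assume that $\Theta$ is the identity outside $Z\times S^{N-1}\times D^d$, for a disc $D^d\subset S^d$. Trivialize $TS^d$ over this disc. Then $\Theta$ is a topological automorphism of the vertical tangent bundle of $X_0\to Z\times S^{N-1}$. It defines a new vector bundle structure on the vertical tangent microbundle.

By (Q5) we obtain a smooth bundle $X$ and a fibre-preserving homeomorphism $X\to X_0$. The two vertical tangent bundles are isomorphic as vector bundles. Under this isomorphism, the topological derivative of the homeomorphism is homotopic to $\Theta$.

Use the vector bundle isomorphism to transfer the stable framing of $X_0$ to $X$. On the common underlying topological manifold, the two framings then differ by $\Theta$. The Pontryagin–Thom fundamental class depends only on the topological framing. Changing the framing multiplies that class by the corresponding unit in stable cohomotopy. Hence
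$$[X]=(1\pm\bar\alpha)\cap[X_0],$$
where $\bar\alpha$ is the pullback of $\alpha_j$ to $X_0$. The sign depends on conventions. Note that $(1+\alpha_j)^{-1}=1-\alpha_j$, because $P^{j\ell}$ is a suspension.

Under Atiyah duality, pushing forward to $Z/\partial Z$ becomes slant product with the stable fundamental class of $S^{N-1}\times S^d$. This sends $1$ to $0$, because that manifold is a framed boundary. It sends $\bar\alpha$ to $\alpha_j$, viewed as a stable cohomotopy class of $Z\simeq P^c$.

Finally,
$$\Sigma^\infty Z/\partial Z\simeq\Sigma^eD(Z_+)\simeq\Sigma^e\mathbb S\vee\Sigma^{e-c}V.$$
Let $\rho$ be the second projection, and put $t=e-c$. Then (2) is a suspension of $\pm D\alpha_j$, and $\dim X-t=j\ell$. ∎

## 5. The obstruction

### Generating functions

Jet spaces carry the contact form $dz-p\,dx$. Let $\Lambda$ be a Legendrian in a jet space, and let $W$ be a compact submanifold of the base. A *generating function for $\Lambda$ over $W$* is a smooth function $F(x,w)$, defined for $x$ near $W$ and $w\in\mathbb R^\nu\oplus\mathbb R^\nu$, such that

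- $\nabla_w(F-q)$ is bounded;
- $0$ is a regular value of $\partial_wF$;
- $(x,w)\mapsto(x,\partial_xF,F)$ maps $\{\partial_wF=0\}$ diffeomorphically onto the part of $\Lambda$ over a neighbourhood of $W$.

Write $F\sim F'$ if the two are related by stabilizations, isometries of $\mathbb R^\nu$, and smooth homotopies through generating functions for $\Lambda$ with a uniform gradient bound. The group $[W,\mathcal M]$ acts on the equivalence classes by $F\mapsto F\oplus u$.

Suppose $\Lambda$ is the zero section near $W$. Then each $F(x,\cdot)$ has exactly one critical point, which is nondegenerate with value $0$. Translating this point to the origin identifies the equivalence classes with $[W,\mathcal M]$. We call this *recentring*.

**Lemma 5 (gluing).** *Let the codimension-zero submanifolds $W_0,W_1$ meet along a common closed boundary hypersurface $C$. Let $F_i$ generate $\Lambda$ over $W_i$, and suppose $F_0\sim F_1$ over $C$. Then $\Lambda$ has a generating function over $W_0\cup W_1$ that agrees with the $F_i$ away from a collar of $C$, up to stabilization and isometry.*

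*Proof.* After stabilization and isometry there is a homotopy $F_s$ over a collar of $C$. Put $F(x,w)=F_{s(x)}(x,w)$, where $s(x)$ passes from $0$ to $1$ across the collar.

Fix a point of $\Lambda$ over $x$, and let $w_s$ be the corresponding critical point of $F_s(x,\cdot)$. The value $F_s(x,w_s)$ is constant in $s$, so $\partial_sF_s=0$ at $w_s$. Thus the term involving $ds$ does not change the generated point.

Differentiating $\partial_wF_s(x,w_s)=0$ shows that $\partial_s\partial_wF_s$ lies in the image of the fibre Hessian. So the critical equation remains regular. ∎

The next lemma is a relative form of Chekanov's theorem. We prove it with Chaperon's formula [Ch].

**Lemma 6.** *Let $F$ generate $\Lambda$ over a codimension-zero submanifold $W$. Let $\psi_\tau$, $0\le\tau\le1$, be a contact isotopy with compact support over the interior of a ball $B\subset\operatorname{int}W$. Then $\psi_1(\Lambda)$ has a generating function over $W$ that is equivalent to $F$ over $\partial W$.*

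*Proof.* By Lemma 5, it suffices to construct a generating function over $B$ that is equivalent to $F$ over $\partial B$. View $B$ in Euclidean space. Cutting off in $w$, and in $x$ away from $B$, we may assume that $F-q$ is globally defined with compact support. Subdividing the isotopy, we may assume that each $\psi=\psi_\tau$ is $C^1$-close to the identity.

Use coordinates $(x,p,c)$ with $c=z-p\cdot x$, so that the contact form is $dc+x\,dp$. Write $(x',p',z')$ for the jet coordinates of $\psi(x,p,c)$. The map $(x,p,c)\mapsto(x',p,c)$ is a diffeomorphism, so we can write
$$z'=S(x',p,c)=c+p\cdot x'+g(x',p,c),$$
with $g$ compactly supported. The contact condition $dz'-p'dx'=\lambda(dc+x\,dp)$, with $\lambda>0$, gives
$$S_{x'}=p',\qquad S_c=\lambda,\qquad S_p=\lambda x.$$

Take $(u,p,w)$ as fibre variables over $x'$, and put
$$G=F(x'+u,w)-p\cdot u,\qquad F'=S(x',p,G-p\cdot x').$$
With $x=x'+u$, the fibre critical equations of $F'$ are
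$$\partial_wF(x,w)=0,\qquad p=\partial_xF(x,w),\qquad x=S_p/S_c.$$
The first is regular in $(x,w)$. The second then determines $p$ regularly, and the third determines $x'$ regularly. So $F'$ generates $\psi(\Lambda)$ over $B$, apart from the condition at infinity.

To obtain that condition, replace $F'$ by $G+\chi\,g(x',p,G-p\cdot x')$. Here $\chi$ is a compactly supported cutoff in the fibre variables, equal to 1 on a very large ball, with $|\nabla\chi|\le1$. The fibre gradient is $(1+\chi g_c)\nabla G$ plus a bounded term. The factor $1+\chi g_c$ is at least $\min(1,\inf\lambda)>0$, and $|\nabla G|\to\infty$. So the critical points are unchanged.

Over $\partial B$, letting $\tau$ decrease to $0$ gives an equivalence with $G$. The family $F(x'+\sigma u,w)-p\cdot u$, for $0\le\sigma\le1$, then joins $G$ to a stabilization of $F$. ∎

### Charge

Let $Q$ be closed, connected and oriented, of dimension $n\geq3$. Let $Y$ be closed and connected. For a ball $B\subset Q$, the boundary orientation identifies $[\partial B,\mathcal M]$ with $\pi_{n-1}\mathcal M$.

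**Definition.** A closed Legendrian $\Lambda\subset J^1(Q\times Y)$ *admits the charge* $y\in\pi_{n-1}\mathcal M$ if, for some ball $B\subset Q$, it has generating functions $F^+$ over $B\times Y$ and $F^-$ over $(Q\setminus\operatorname{int}B)\times Y$ with
$$F^+\sim F^-\oplus y\quad\text{over }\partial B\times Y.$$

We identify a Lagrangian knot $K$ with its Legendrian lift that is standard at infinity. It *admits the charge* $y$ if it has a generating function over a large ball whose boundary restriction is $y$. We do not need charges to be unique.

**Proposition 7.**

1. *If the definition holds for one ball $B\subset Q$, it holds for every ball.*
2. *Admitting the charge $y$ is invariant under Legendrian isotopy.*
3. *Suppose $\Lambda$ admits $y$ and is the zero section near $B\times Y$. If $K$ admits $y'$, then implanting $K\times Y$ over $B\times Y$ gives a Legendrian that admits $y+y'$.*
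4. *If $Q$ is spin$^c$ and the zero section admits $y$, then $\kappa(y)=0$.*

*Proof.* (1) Any two balls are joined by a chain in which consecutive balls are nested. So suppose $B\subset\operatorname{int}B'$, and extend $y$ over the shell between them. We suppress $Y$ from the notation.

Given $F^\pm$ for $B$, glue $F^+$ to $F^-\oplus y$ over the shell. This gives a function over $B'$, and together with the restriction of $F^-$ it satisfies the definition for $B'$.

Conversely, given $F^\pm$ for $B'$, glue $F^-$ to $F^+\oplus(-y)$ over the shell. Together with the restriction of $F^+$, the result satisfies the definition for $B$.

(2) Extend the Legendrian isotopy to a compactly supported contact isotopy. By contact fragmentation [Ba], its time-one map is a product of time-one maps of contact isotopies supported over small balls of $Q\times Y$. Each small ball lies in the interior of some $B\times Y$. For each factor, use (1) to pass to that $B$, and apply Lemma 6 to $F^+$.

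(3) By (1) we may use the given ball $B$. Then $F^+$ corresponds to a class $u\in[B\times Y,\mathcal M]$. Replace it by $F_K\oplus u$, where $F_K$ generates $K$ with boundary class $y'$.

(4) Recentre $F^\pm$ and restrict to a point of $Y$. Since $B$ is contractible, $-y$ extends to a map $Q\setminus\operatorname{int}B\to\mathcal M$. This manifold is a spin$^c$ null-bordism of $\partial B$. So the K-homology fundamental class of $\partial B$ vanishes in it, and $\kappa(y)=0$. ∎

## 6. Construction of the knot

**Proposition 8.** *For all sufficiently large odd $n$ there are Lagrangian knots $K,\overline K\subset T^*\mathbb R^n$ and a class $y\in\pi_{n-1}\mathcal M$ such that*

1. *$K$ admits the charge $y$, and $\kappa(y)$ has order $2^r$;*
2. *$\overline K$ admits the charge $-y$, and $K\#\overline K$ is isotopic to $\mathbb R^n$ by a compactly supported isotopy of Lagrangian knots;*
3. *$K$ is diffeomorphic to $\mathbb R^n$ by a map that is the identity outside a compact set.*

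*Proof.* There are finitely many odd residue classes mod $\ell$, so we treat one at a time.

**Step 1: choices.** Take $\varphi:P^a\to\mathcal M$ from Proposition 1. Choose $\nu\ge2$ so large that $\varphi$ lands in $\mathcal M(\mathbb R^\nu)$ and $\nabla\circ\varphi$ is null in $\mathcal D(\mathbb R^\nu)$. Apply Proposition 4 with $N=2\nu$ to obtain $X,Z,\rho,t$. These data are now fixed.

Let $n\equiv a\pmod\ell$ be large, and in particular $n\ge2\dim X+3$. Put
$$s=n-\dim X-1,\qquad Z_s=Z\times[-1,1]^s.$$
By Freudenthal's theorem, $\Sigma^s\rho$ is represented by a map $Z_s/\partial Z_s\to P^{t+s+1}$. Since $t+s+1\equiv n\equiv a\pmod\ell$, we can form
$$f:Z_s/\partial Z_s\longrightarrow P^{t+s+1}\xrightarrow{A^i}P^a\xrightarrow{\varphi}\mathcal M(\mathbb R^\nu).$$
Represent $f$ by a smooth family $f_z$ such that $f_z=q$ for $z$ near $\partial Z_s$, and all $f_z-q$ are supported in one ball of $\mathbb R^N$.

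**Step 2: an embedded block.** Consider the equation $\nabla f_z(w)=v$. It has a unique solution $w$, which is nondegenerate, in each of the following cases:

- $z$ is near $\partial Z_s$;
- $|v|\le2\varepsilon$, for $\varepsilon$ small, by compactness and the inverse function theorem;
- $|v|\ge R/2$, for $R$ large, since any solution then lies where $f_z=q$.

Put $U_0=Z_s\times\{\varepsilon\le|v|\le R\}$. Choose a smooth function $c$ on $U_0$ that, near $\partial U_0$, equals the unique critical value of $f_z-\langle v,\cdot\rangle$. Define
$$F(z,v,w)=f_z(w)-\langle v,w\rangle-c(z,v).$$
The critical equation $v=\nabla f_z(w)$ is regular, and $F$ generates the zero section near $\partial U_0$.

The Lagrangian generated in $T^*U_0$ is *embedded*. Indeed, the $v$-component of the generated covector is $-w-\partial_vc$. Together with the base point, it determines $w$.

**Step 3: placing the block in $\mathbb R^n$.** Embed $X$ in $\mathbb R^n$, and trivialize its normal bundle according to its stable framing. This gives a codimension-zero embedding of
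$$U=X\times[-1,1]^s\times[0,1]$$
in $\mathbb R^n$. Identify the annulus with $S^{N-1}\times[0,1]$. The bundle $X\to Z\times S^{N-1}$ then gives a bundle $U\to U_0$ with closed fibres.

Pull $F$ back to $U$. Pullback of covectors by a submersion is injective, so the resulting exact Lagrangian in $T^*U$ is still embedded. It is the zero section near $\partial U$. Extend it by the zero section, and call the resulting Lagrangian knot $K=K(f)$.

Varying $\varepsilon$, $R$ or $c$, or deforming $f$ relative to $\partial Z_s$, changes $K(f)$ by a compactly supported isotopy of Lagrangian knots. For $f\equiv q$ we obtain the trivial knot.

**Step 4: the charge.** Recentring $F$ gives a map $b:\partial U\to\mathcal M$. We deform $b$ on two faces, each time recentring and subtracting the critical value.

- On the inner face $|v|=\varepsilon$, shrink $v$ to $0$.
- On the outer face $|v|=R$, deform $f_z$ linearly to $q$.

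Throughout, there is exactly one critical point, and it is nondegenerate. Both homotopies are constant at $q$ for $z$ near $\partial Z_s$. So $b$ is homotopic to the composite
$$\partial U\to(X\times[-1,1]^s)/\partial\to Z_s/\partial Z_s\xrightarrow{f}\mathcal M,$$
where the first map collapses everything outside the inner face.

Round the corners of $U$, and frame $\partial U$ as a hypersurface of $\mathbb R^n$. Put $y=b_*[\partial U]\in\pi_{n-1}\mathfrak m$. Up to a sign independent of $f$, this is the stable composite
$$S^{n-1}\xrightarrow{\Sigma^s(2)}P^{t+s+1}\xrightarrow{A^i}P^a\xrightarrow{\varphi}\mathfrak m.$$
On reduced $KU_0$, the first map is onto $\mathbb Z/2^r$, the second is an isomorphism, and the third is injective. So $\kappa(y)$ has order $2^r$.

To see that $K$ admits $y$, take a large ball $B\supset U$ and put $W=B\setminus\operatorname{int}U$. Since $\mathfrak m^1(B)=\pi_{-1}\mathfrak m=0$, the Mayer–Vietoris sequence gives $u_U\in[U,\mathcal M]$ and $u_W\in[W,\mathcal M]$ with
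$$b+u_U=u_W\quad\text{on }\partial U.$$
By Lemma 5, the functions $F\oplus u_U$ and $u_W$ glue to a generating function for $K$ over $B$. Its boundary class is
$$(u_W)_*[\partial B]=(u_W)_*[\partial U]=b_*[\partial U]+(u_U)_*[\partial U]=y.$$
The first equality uses the framed bordism $W$. The last uses the framed null-bordism $U$. This proves (1).

**Step 5: the inverse.** Let $\bar f$ be $f$ composed with a reflection in one coordinate of $[-1,1]^s$, and put $\overline K=K(\bar f)$. By Step 4 it admits $-y$.

The concatenation $f*\bar f$ in that coordinate is null-homotopic relative to the boundary. So $K(f*\bar f)$ is trivial. On the other hand, $K(f*\bar f)$ results from performing the constructions for $f$ and $\bar f$ in tubular neighbourhoods of two disjoint framed copies of $X$. Since $n\ge2\dim X+3$, an ambient isotopy moves these copies into disjoint balls. So $K(f*\bar f)$ is isotopic to $K\#\overline K$. This proves (2).

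**Step 6: the diffeomorphism type.** By the choice of $\nu$, there is a homotopy $u_z^\tau$ in $\mathcal D(\mathbb R^\nu)$ from $\nabla f_z$ to $\nabla q$. After smoothing and cutting off, we may assume that $u^\tau_z(w)=\nabla q(w)$ whenever $z$ is near $\partial Z_s$ or $w$ lies outside a fixed ball. Choose $\varepsilon$ small and $R$ large for this whole family.

Write $(z(x),v(x))\in U_0$ for the image of $x\in U$, and put
$$C_\tau=\{(x,w)\in U\times\mathbb R^N: u^\tau_{z(x)}(w)=v(x)\}.$$
The equation is regular, because $U\to U_0$ is a submersion. So the $C_\tau$ form a smooth family of compact manifolds. Over a neighbourhood of $\partial U$, each projects diffeomorphically to $U$. By Ehresmann's theorem, $C_0\cong C_1$ relative to a neighbourhood of the boundary. But $C_0$ is the part of $K$ over $U$, and $C_1\cong U$ by projection. This proves (3). ∎

## 7. Proof of the theorem

Choose $r$ with $2^r>4k$, and take $K,\overline K,y$ from Proposition 8. For $i\ge0$, let $K_i$ be the connected sum of $i$ copies of $K$. It is diffeomorphic to $\mathbb R^n$ relative to infinity.

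The zero section admits the charge $0$. So by Proposition 7(3), the lift of $(Q\#K_i)\times Y$ admits $iy$. Conversely, for spin$^c$ $Q$ and any integer $m$,
$$\text{if the lift of }(Q\#K_i)\times Y\text{ admits }my,\text{ then }m\equiv i\pmod{2^r}.\tag{3}$$
To prove this, implant $i$ copies of $\overline K$. The result admits $(m-i)y$ and is Legendrian isotopic to the zero section. Proposition 7(2) and 7(4) give $(m-i)\kappa(y)=0$.

**Proof of (b).** A Hamiltonian isotopy of closed connected exact Lagrangians lifts to a Legendrian isotopy. If the lifts for $i$ and $j$ are Legendrian isotopic, the first admits $jy$. By (3), $i=j$.

**Proof of (c).** A compactly supported Lagrangian isotopy from $K_i$ to $K_j$ gives an isotopy of Lagrangian spheres in $T^*S^n$. This lifts to a Legendrian isotopy, so $i=j$ by (b).

**Proof of (a).** We lift to the contact sphere $S^{2n+1}$ and then reduce to (3).

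*The lift.* A Weinstein neighbourhood of $\mathbb RP^n$ lifts through the Hopf fibration. This gives a contact embedding $\iota$ of a neighbourhood of the zero section of $J^1S^n$ into $S^{2n+1}$, extending the real sphere $S^n$.

Since $n$ is odd, the antipodal map preserves orientation. So the preimage of $\mathbb RP^n\#K_i$ in $T^*S^n$ is $S^n\#K_{2i}$. After rescaling the fibres, its Legendrian lift is carried by $\iota$ to a Legendrian sphere $\Lambda_i\subset S^{2n+1}$. This sphere is a horizontal lift of $\mathbb RP^n\#K_i$, and the other connected horizontal lifts are the $e^{\sqrt{-1}\theta}\Lambda_i$.

*A chart.* Fix $o\in S^n$ away from the implanted balls. The Cayley transform gives a coorientation-preserving contactomorphism
$$(S^{2n+1}\setminus o,\ S^n\setminus o)\cong(J^1\mathbb R^n,\ \text{zero section}).$$
We may take it to preserve the orientation of the zero section. The stabilizer $O(n)\subset O(n+1)$ of $o$ acts in this chart by linear isometries of $\mathbb R^n$.

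In this chart, $\Lambda_i$ is isotopic with compact support to the lift of $K_{2i}$. To see this, restrict $\iota$ over a ball in $S^n\setminus o$ containing the implanted balls, and put $\delta_\tau(x,p,z)=(x,\tau p,\tau z)$. As $\tau\to0$, the maps $\delta_\tau^{-1}\iota\delta_\tau$ converge smoothly to a contact embedding that is linear in $(p,z)$. The contact condition forces this limit to have the form
$$j^1u\mapsto j^1\big((\lambda u)\circ\iota_0^{-1}\big),$$
where $\iota_0$ is the map on zero sections and $\lambda$ is a positive function. Deforming $\lambda$ to $1$ completes the isotopy.

*From a symplectomorphism to an isotopy.* Suppose a symplectomorphism carries $\mathbb RP^n\#K_i$ to $\mathbb RP^n\#K_j$. Since $\mathbb CP^n$ is simply connected, it lifts to a strict contactomorphism of $S^{2n+1}$. After a Hopf rotation, the lift carries $\Lambda_i$ to $\Lambda_j$.

The sphere $\Lambda_i$ misses a point of $S^{2n+1}$, so it lies in a Darboux ball. Any two coorientation-preserving contact embeddings of a standard ball are isotopic [Ge, Theorem 2.6.7]. Hence there is a Legendrian isotopy $\Lambda^\tau$ from $\Lambda_i$ to $\Lambda_j$.

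*Fixing the isotopy near $o$.* Choose a path of points $o_\tau\in\Lambda^\tau$ with $o_0=o_1=o$, and a path of orthonormal bases of $T_{o_\tau}\Lambda^\tau$. Together with $o_\tau$, each is a unitary basis of $\mathbb C^{n+1}$. Let $g_\tau\in U(n+1)$ carry the initial basis to the basis at time $\tau$. Then $g_0=1$ and $g_1\in O(n)$. All the Legendrians $g_\tau^{-1}\Lambda^\tau$ are tangent to $S^n$ at $o$.

Take a Darboux chart centred at $o$ in which $S^n$ is the zero section. Near $o$, these Legendrians are the 1-jets of functions $u_\tau=O(|x|^3)$, with $u_0=u_1=0$. Cut the $u_\tau$ off to zero in a sufficiently small neighbourhood of the origin. This preserves embeddedness and makes the isotopy stationary near $o$.

*Conclusion.* In the Cayley chart we now have a compactly supported Legendrian isotopy from $K_{2i}$ to $g_1^{-1}K_{2j}$. Implant it in $J^1S^n$. The isometry $g_1^{-1}$ extends to $S^n$, and transporting generating functions by it multiplies a charge by $\det g_1=\pm1$. So the lift of $S^n\#K_{2i}$ admits the charge $\pm2jy$. By (3),
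$$2i\equiv\pm2j\pmod{2^r}.$$
Since $0\le i,j<k$ and $2^r>4k$, this forces $i=j$. ∎

## References

- [Ad] J. F. Adams, *On the groups J(X), IV*, Topology 5 (1966).
- [AIS] D. Álvarez-Gavela, K. Igusa, M. Sullivan, *Legendrian and Lagrangian higher torsion*, arXiv:2603.28007.
- [AK] M. Abouzaid, T. Kragh, *Simple homotopy equivalence of nearby Lagrangians*, Acta Math. 220 (2018).
- [Ar] V. I. Arnold, *First steps in symplectic topology*, Russian Math. Surveys 41 (1986).
- [Ba] A. Banyaga, *The Structure of Classical Diffeomorphism Groups*, Kluwer, 1997.
- [BC] P. Biran, O. Cornea, *Rigidity and uniruling for Lagrangian submanifolds*, Geom. Topol. 13 (2009).
- [BHM] M. Bökstedt, W.-C. Hsiang, I. Madsen, *The cyclotomic trace and algebraic K-theory of spaces*, Invent. Math. 111 (1993).
- [Ch] M. Chaperon, *On generating families*, The Floer Memorial Volume, Birkhäuser, 1995.
- [CS] D. Crowley, T. Schick, *The Gromoll filtration, KO-characteristic classes and metrics of positive scalar curvature*, Geom. Topol. 17 (2013).
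- [DGI] G. Dimitroglou Rizell, E. Goodman, A. Ivrii, *Lagrangian isotopy of tori in $S^2\times S^2$ and $\mathbb CP^2$*, Geom. Funct. Anal. 26 (2016).
- [EG] Y. Eliashberg, M. Gromov, *Lagrangian intersection theory: finite-dimensional approach*, Amer. Math. Soc. Transl. 186 (1998).
- [EP] Y. Eliashberg, L. Polterovich, *Local Lagrangian 2-knots are trivial*, Ann. of Math. 144 (1996).
- [Ge] H. Geiges, *An Introduction to Contact Topology*, Cambridge Univ. Press, 2008.
- [Hi] R. Hind, *Lagrangian unknottedness in Stein surfaces*, Asian J. Math. 16 (2012).
- [KiS] R. Kirby, L. Siebenmann, *Foundational Essays on Topological Manifolds, Smoothings, and Triangulations*, Ann. of Math. Studies 88, 1977.
- [KoS] M. Konstantinov, J. Smith, *Monotone Lagrangians in $\mathbb{CP}^n$ of minimal Maslov number $n+1$*, arXiv:1810.00833.
- [Kr] T. Kragh, *Generating functions in $\mathbb R^{2n}$ and the Hatcher–Waldhausen map*, arXiv:1804.02557.
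- [Ku] N. Kuhn, *A guide to telescopic functors*, Homology Homotopy Appl. 10 (2008).
- [Ma] J. P. May, *$E_\infty$ Ring Spaces and $E_\infty$ Ring Spectra*, Lecture Notes in Math. 577, 1977.
- [MM] I. Madsen, R. J. Milgram, *The Classifying Spaces for Surgery and Cobordism of Manifolds*, Ann. of Math. Studies 92, 1979.
- [OA] OpenAI, *A counterexample to the nearby Lagrangian conjecture*, preprint, September 2026, github.com/openai/math.
- [Og] V. Oganesyan, *Zoo of monotone Lagrangians in $\mathbb CP^n$*, arXiv:2110.11326.
- [Ra] D. Ravenel, *Localization with respect to certain periodic homology theories*, Amer. J. Math. 106 (1984).
- [Ro] J. Rognes, *Two-primary algebraic K-theory of pointed spaces*, Topology 41 (2002).
- [WJR] F. Waldhausen, B. Jahren, J. Rognes, *Spaces of PL Manifolds and Categories of Simple Maps*, Ann. of Math. Studies 186, 2013.
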